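\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\sV}{\mathsf V}
\newcommand{\sT}{\mathsf T}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Nematic flow with variable degree of orientation]
{Partial regularity for Ericksen's flow of nematic liquid crystals with variable degree of orientation in dimension three}
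\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Caffarelli--Kohn--Nirenberg theorem for Ericksen's equations of nematic flow with variable degree of orientation $s$ in $\T^3$. We allow the full Leslie stress, any elastic ratio $k>0$, and oriented or unoriented directors. All finite energy data admit a global suitable weak solution. Outside a set of zero one-dimensional parabolic Hausdorff measure, every point is either a smooth point of the solution or a defect, where $s$ vanishes in the Lebesgue sense. If the flow does not induce order in the isotropic state, then the exceptional set is closed, and outside it the order parameter is H\"older continuous across the defects.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the regularity of three-dimensional flows of nematic liquid crystals in Ericksen's theory \cite{E}. The theory supplements the director $n$ by a degree of orientation $s$. Point and line defects then have finite energy, because the material can melt, with $s=0$, at their cores. Its premise is that the singularities of the director are confined to $\{s=0\}$. We show that this holds for the hydrodynamic equations, up to an exceptional set of the size found by Caffarelli--Kohn--Nirenberg \cite{CKN} for the Navier--Stokes equations.

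We first describe the system. The unknowns are the velocity $u$, the pressure $p$, the degree of orientation $s\in[0,1]$, and a director $n$ with values in $\mathbb S^2$ or $\mathbb{RP}^2$. For $k>0$, the elastic energy is
$$\int_{\T^3}\Big(\frac k2|\nabla s|^2+\frac12s^2|\nabla n|^2+\psi(s)\Big)dx,\qquad \T^3=\R^3/\mathbb Z^3 .$$
Let $D$ and $\omega$ be the symmetric and antisymmetric parts of $\nabla u=(\partial_ju_i)$. Write
$$\dot f=\partial_tf+u\cdot\nabla f,\quad \mathring n=\dot n-\omega n,\quad v^\perp=v-(v\cdot n)n,\quad (\nabla n\odot\nabla n)_{ij}=\partial_in\cdot\partial_jn .$$
Ericksen's equations are
\begin{equation}\label{E}
\begin{cases}
\beta_2\dot s+\beta_1\,n\cdot Dn=k\Delta s-s|\nabla n|^2-\psi'(s),\\
\gamma_1\mathring n+\gamma_2(Dn)^\perp=\Dv(s^2\nabla n)+s^2|\nabla n|^2n,\\
\dot u+\nabla p=\Dv\big(\sigma-k\nabla s\otimes\nabla s-s^2\nabla n\odot\nabla n\big),\qquad \Dv u=0,
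\end{cases}
\end{equation}
where $(\Dv\sigma)_i=\partial_j\sigma_{ij}$ and
$$\sigma=(\beta_1\dot s+\alpha_1\,n\cdot Dn)\,n\otimes n+\alpha_2\mathring n\otimes n+\alpha_3n\otimes\mathring n+\alpha_4D+\alpha_5Dn\otimes n+\alpha_6n\otimes Dn .$$
The coefficients depend on $s$, and we make the following assumptions.
\begin{enumerate}
\item[(A1)] The relations $\gamma_1=\alpha_3-\alpha_2$ and $\gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3$ hold. The functions $\alpha_i$, $\beta_i$, $\psi$ and $\gamma_1/s^2$ belong to $C^\infty([0,1])$.
\item[(A2)] The functions $\beta_2$ and $\gamma_1/s^2$ are positive on $[0,1]$. The quadratic form
$$\sV_0D:D=\alpha_4|D|^2+\Big(\alpha_1-\frac{\beta_1^2}{\beta_2}\Big)(n\cdot Dn)^2+(\alpha_5+\alpha_6)|Dn|^2-\frac{\gamma_2^2}{\gamma_1}|(Dn)^\perp|^2$$
is uniformly positive definite on traceless symmetric matrices.
\item[(A3)] At $s=0$ we have $\alpha_1=\alpha_5=\alpha_6=\psi'=0$ and $\gamma_2'=2\beta_1$.
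\item[(A4)] At $s=1$ we have $\beta_1=0$ and $\psi'\ge0$.
\end{enumerate}
Assumption (A2) expresses strict dissipation. Assumption (A3) says that, to leading order near $s=0$, the stress depends on $(s,n)$ only through the tensor $s\,n\otimes n$. Assumption (A4) keeps $s\le1$. The number $\beta_1(0)$ measures the order that a straining flow induces in the isotropic state. It vanishes in the co-rotational case $\beta_1=\gamma_2=0$, and more generally whenever $\gamma_2/\gamma_1$ is bounded.

Following Lin \cite{L89,L91}, we regard $(s,n)$ as a map into a cone. By Nash's theorem there is an embedding $\iota$ of $\mathbb S^2$ (or $\mathbb{RP}^2$) onto a submanifold $M$ of some unit sphere $\mathbb S^{N-1}$, with $|d\iota(v)|^2=|v|^2/k$. Set
$$R=\sqrt k,\qquad y=Rs\,\iota(n)\in\C:=\{\rho m:\rho\ge0,\ m\in M\},\qquad \Psi(y)=\psi(|y|/R).$$
Then $\nabla y\odot\nabla y=k\nabla s\otimes\nabla s+s^2\nabla n\odot\nabla n$. For $y\ne0$, let $\hat y=y/|y|$ and let $\Pi(y)$ be the orthogonal projection onto $T_y\C$. The molecular field is $h=\Pi(y)\Delta y-\nabla\Psi(y)$. If $h_s,h_n$ are the right hand sides of the first two equations in \eqref{E}, then $h\cdot\delta y=h_s\delta s+h_n\cdot\delta n$ for every tangent vector $\delta y=R(\iota\,\delta s+s\,d\iota(\delta n))$.

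For a matrix $\xi$ with symmetric and antisymmetric parts $D$ and $\omega$, let $\sA(y)\xi$ be the tangent vector given by
$$\delta s=-\frac{\beta_1}{\beta_2}\,n\cdot Dn,\qquad \delta n=\omega n-\frac{\gamma_2}{\gamma_1}(Dn)^\perp .$$
With $a=k/\beta_2$ and $b=s^2/\gamma_1$, viewed as functions of $|y|$, put
$$\sM(y)=a\,\hat y\otimes\hat y+b\,(I-\hat y\otimes\hat y),\qquad \sV(y)\xi=\sV_0D+\lambda(\tr\xi)I-\nu\xi^\top .$$
The last two terms do not affect $\Dv(\sV\nabla u)$. Solving for $\dot s$ and $\mathring n$ gives $\sigma=\sV_0D-\sA^*h$. After a change of pressure, \eqref{E} therefore becomes
\begin{equation}\label{S}
\begin{cases}
\dot y=\sA(y)\nabla u+\sM(y)h,\\
\dot u+\nabla p=\Dv\sT-h\cdot\nabla y,\qquad \Dv u=0,
\end{cases}
\qquad \sT=\sV(y)\nabla u-\sA(y)^*h .
\end{equation}
The coefficients $\sA,\sM,\sV$ are smooth functions of $(|y|,\hat y)\in[0,R]\times M$. We fix $\lambda$ large and $\nu>0$ small, so that
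\begin{equation}\label{coerc}
\sM\ge\nu I,\qquad \sV\xi:\xi\ge\nu|\xi|^2,\qquad y\cdot\sA(y)\xi=0\ \text{ if }|y|=R .
\end{equation}
Let $\sQ(y)=\beta_1(0)\,s\,n\otimes n$, and let $d\sQ$ be its differential along $\C$, taken to be zero on normal vectors. Let $\sV_*\xi=\alpha_4(0)D+\lambda(\tr\xi)I-\nu\xi^\top$. By (A3),
\begin{equation}\label{vertex}
\sA^*=-d\sQ\,\sM,\qquad \sV=\sV_*+d\sQ\,\sA\qquad\text{on }\{0\}\times M .
\end{equation}
In particular $\sV_*\xi:\xi\ge\nu|\xi|^2$. If $\beta_1(0)=0$, then $\sA(y)$ and $\sV(y)-\sV_*$ are $O(|y|)$. At the vertex, where the fluid is isotropic, we set $\sA(0)=0$, $\sV(0)=\sV_*$ and $\sM(0)=\nu I$.

The basic structure of \eqref{S} is its energy law. The terms containing $\sA$ cancel, and smooth solutions satisfy
\begin{equation}\label{LEI}
\partial_t\mathfrak e+\nu\big(|\nabla u|^2+|h|^2\big)\le\Dv\mathfrak f,
\end{equation}
where
$$\mathfrak e=\tfrac12|u|^2+\tfrac12|\nabla y|^2+\Psi(y),\qquad \mathfrak f_j=\partial_ty\cdot\partial_jy+\sT_{ij}u_i-\big(\tfrac12|u|^2+p\big)u_j .$$

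\medskip
\noindent{\bf Notation.} For $z=(x,t)$ we write
$$Q_r(z)=B_r(x)\times(t-r^2,t),\qquad Q^*_r(z)=B_r(x)\times(t-r^2,t+r^2).$$
The means of $y$ over these cylinders are $y_{z,r}$ and $y^*_{z,r}$. The one-dimensional parabolic Hausdorff measure is $\mathcal P^1$. A function is called \emph{smooth} if its spatial derivatives of all orders are continuous in $(x,t)$.

\medskip
The static theory of Ericksen's model is well developed. Lin \cite{L89,L91} and Ambrosio \cite{A} proved existence and regularity of minimizers, and their defects were analyzed by Hardt--Lin \cite{HL} and Alper--Hardt--Lin \cite{AHL}. Evolution without fluid motion was studied by Calderer--Golovaty--Lin--Liu \cite{CGLL} and Barrett--Feng--Prohl \cite{BFP}, and special flows by Calderer--Liu \cite{CL}. The recent regularity theory of the harmonic map heat flow into CAT(0) spaces, due to Lin--Segatti--Sire--Wang \cite{LSSW} and Zhang--Zhu \cite{ZZ}, applies to the cone over $\mathbb S^2$ when $k\le1$, again without a fluid.

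For three-dimensional flows, partial regularity is known in models whose order parameter ranges over a linear space, or an open subset of one, and remains smooth at defects. We refer to Lin--Liu \cite{LL} for a Ginzburg--Landau substitute for \eqref{E}, to Du--Hu--Wang \cite{DHW} for the co-rotational Beris--Edwards system, and to Du--Wang \cite{DW} for a model with stretching. For unit directors, Lin--Wang \cite{LW} constructed weak solutions under a hemisphere condition on the data. To our knowledge, no partial regularity theorem has been available for \eqref{E} itself. Its director equation degenerates on $\{s=0\}$. Equivalently, the target $\C$ is singular. Consequently the energy law gives no bound for $\nabla^2y$ in $L^2$, and such a bound underlies \cite{LL,DHW,DW}.

We use the following notions of solution.

\begin{Definition}\label{def:tension}
A continuous map $y\in H^1(U;\C)$ has \emph{tension} $\tau\in L^2(U;\R^N)$ if $y\in H^2_\loc(\{y\ne0\})$, $\tau=\Pi(y)\Delta y$ on $\{y\neq0\}$, $\tau=0$ on $\{y=0\}$, and
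$$\tfrac12\Delta|y|^2=|\nabla y|^2+y\cdot\tau,\qquad \Dv\big(\nabla y\odot\nabla y-\tfrac12|\nabla y|^2I\big)=\tau\cdot\nabla y$$
in the sense of distributions in all of $U$.
\end{Definition}

\begin{Definition}\label{def:suitable}
A \emph{suitable weak solution} consists of $u,p,y,h$ on $\T^3\times(0,\infty)$, with $y\in\C$ and $|y|\le R$, such that:
\begin{enumerate}
\item[(a)] on bounded time intervals, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$, $p\in L^2_tL^{4/3}_x$, $y\in L^\infty_tH^1_x$ and $h\in L^2_tL^2_x$;
\item[(b)] for some $\alpha\in(0,\frac12]$ and a.e. $t$, the map $y(\cdot,t)$ belongs to $C^\alpha(\T^3)$ and has tension $h+\nabla\Psi(y)$;
\item[(c)] \eqref{S} and \eqref{LEI} hold in the sense of distributions.
\end{enumerate}
\end{Definition}

The flux $\mathfrak f$ is integrable by Lemma \ref{flux} below. By (b), the momentum equation also holds in the divergence form of \eqref{E}, with no defect measure. Here is our main result.

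\begin{Theorem}\label{main}
Let $k>0$ and assume {\rm(A1)--(A4)}. For every divergence free $u_0\in L^2(\T^3;\R^3)$ and every $y_0\in H^1(\T^3;\C)$ with $|y_0|\le R$, there is a suitable weak solution with initial data $(u_0,y_0)$. Every suitable weak solution has the following properties.
\begin{enumerate}
\item[(i)] There are an open set $\mathcal O$ and a set $\Sigma$ in $\T^3\times(0,\infty)$, with $\mathcal P^1(\Sigma)=0$, such that $s>0$ and $(u,s,n)$ is smooth in $\mathcal O$, and
$$\lim_{r\to0}\fint_{Q_r^*(z)}s^2=0\qquad\text{for every }z\notin\mathcal O\cup\Sigma .$$
\item[(ii)] If $\beta_1(0)=0$, then $\Sigma$ can be taken relatively closed, $y$ is locally H\"older continuous outside $\Sigma$, and $\mathcal O=\{s>0\}\setminus\Sigma$. Moreover, for some $\gamma>0$, small $r$ and a.e. $t$,
$$\int_{B_r(x)}\big(|u|^2+|\nabla y|^2\big)(\cdot,t)\le Cr^{1+2\gamma},$$
locally uniformly for $(x,t)\notin\Sigma$.
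\end{enumerate}
If the data do not depend on $x_3$, there is a solution for which $\Sigma$ is empty.
\end{Theorem}

The theorem does not estimate the size of the defect set, and it does not assert that $u$ is bounded at defects. The main steps of the proof are as follows.
\begin{enumerate}
\item The equation for $|y|^2$ bounds the flux $|\nabla y|^2|u|$ without second derivatives of $y$.
\item On time slices we use Almgren's frequency function, which Lin \cite{L91} applied to minimizers. It shows that a map has no zeros, and satisfies an $H^2$ estimate, if its energy and tension are small compared with its mean. This gives strong compactness for a homogeneous penalization of the type used by Chen--Struwe \cite{CS}. Compactness is obtained slice by slice, as in \cite{LW}.
\item We prove decay by the blow-up method of Lin \cite{L98}. If the mean of $y$ dominates its oscillation, the limit is a linear system with frozen coefficients whose top order coupling terms cancel. This mechanism is due to Du--Hu--Wang \cite{DHW}. Otherwise the limit takes values in the cone, and the gradients are not known to converge strongly. We then identify the limiting energy density with the Riesz measure of a subcaloric function, which forces decay at some later scale.
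\item A second blow-up, based on subharmonicity, shows that the decay starts wherever the scaled dissipation tends to zero, except at the defects in part (i).
\end{enumerate}

Section 2 contains the elliptic estimates, and \S3 the construction of solutions. Section 4 treats a linear system of Stokes type. The $\eps$-regularity theorem is proved in \S5, and the proof of Theorem \ref{main} is completed in \S6.

\section{Elliptic estimates for maps into the cone}

Fix a function $W\ge0$ on $\R^N$ that is homogeneous of degree two, is smooth away from $0$, vanishes exactly on $\C$, and equals $\frac12\dist^2(\cdot,\C)$ in a conical neighborhood of $\C\setminus\{0\}$. Then $\nabla W$ is Lipschitz, and for $y\ne0$,
\begin{equation}\label{W}
y\cdot\nabla W=2W,\qquad W\le C|\nabla W|^2,\qquad \nabla^2W\ge-C\frac{|\nabla W|}{|y|}I .
\end{equation}
To see the inequalities, let $|y|=1$. Near $\C$ we have $|\nabla W|=\dist(y,\C)$, and $\nabla^2W$ differs from an orthogonal projection by $O(\dist(y,\C))$. Away from $\C$, Euler's identity bounds $|\nabla W|$ from below.

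For $\eps>0$, let $\mathcal T_\eps(U)$ be the set of pairs $(y,\tau)$ with $y\in H^2(U;\R^N)$ and $\tau=\Delta y-\eps^{-2}\nabla W(y)$. Let $\mathcal T_0(U)$ be the set of pairs in Definition \ref{def:tension}. Put $w=\eps^{-2}W(y)$ if $\eps>0$ and $w=0$ if $\eps=0$, and let $e=|\nabla y|^2+2w$. For every $\eps\ge0$,
\begin{equation}\label{id}
\tfrac12\Delta|y|^2=e+y\cdot\tau,\qquad \Dv\big(\nabla y\odot\nabla y-\tfrac12eI\big)=\tau\cdot\nabla y .
\end{equation}
For $c,r>0$, the change $(y,\tau)\mapsto(cy,cr^2\tau)(x_0+r\,\cdot)$ maps $\mathcal T_\eps$ to $\mathcal T_{\eps/r}$. All constants in this section are independent of $\eps\ge0$.

\begin{Lemma}\label{flux}
If $(y,\tau)\in\mathcal T_\eps(\T^3)$, $|y|\le R$ and $0\le f\in H^1(\T^3)$, then
$$\int ef\le R\int\big(|\nabla y||\nabla f|+|\tau|f\big).$$
\end{Lemma}

\begin{proof}
Test the first identity in \eqref{id} with mollifications of $f$, integrate by parts once, and apply Fatou's lemma.
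\end{proof}

\begin{Lemma}\label{H2}
There is $\delta_0\in(0,\frac12)$ such that, if $(y,\tau)\in\mathcal T_\eps(B_1)$ and $|y-y_1|\le\delta_0|y_1|$ in $B_1$ for some constant $y_1\ne0$, then
\begin{equation}\label{H2est}
\int_{B_{1/2}}|\nabla^2y|^2\le C\int_{B_1}\big(|\nabla y|^2+|\tau|^2\big).
\end{equation}
\end{Lemma}

\begin{proof}
We may assume $|y_1|=1$. Let $\zeta\in C_c^\infty(B_1)$ be a cut-off function for $B_{1/2}$, let $\Xi=\Delta y-\tau$, and let $X$ be the integral on the right of \eqref{H2est}.

If $\eps=0$, then $|\Xi|\le C|\nabla y|^2$, since $\Xi$ is given by the second fundamental form of $\C$. If $\eps>0$, then $\Xi=\eps^{-2}\nabla W(y)$. Integration by parts and \eqref{W} give
$$\int|\Xi|^2\zeta^2=\int\Xi\cdot(\Delta y-\tau)\zeta^2\le C\int|\Xi|\zeta\,\big(|\nabla y|^2\zeta+|\nabla y||\nabla\zeta|+|\tau|\zeta\big).$$
In both cases,
$$\int|\nabla^2y|^2\zeta^2\le C\int|\Delta y|^2\zeta^2+CX\le C\int|\nabla y|^4\zeta^2+CX .$$
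On the other hand, $\int|\nabla y|^4\zeta^2=-\int(y-y_1)\cdot\Dv(|\nabla y|^2\nabla y\,\zeta^2)$, so
$$\int|\nabla y|^4\zeta^2\le C\delta_0^2\Big(\int|\nabla^2y|^2\zeta^2+X\Big).$$
For small $\delta_0$ these inequalities imply \eqref{H2est}.
\end{proof}

We now replace the pointwise hypothesis by an integral one.

\begin{Lemma}\label{clear}
For each $\alpha\in(0,\frac12]$ there is $\eta=\eta(\alpha)>0$ with the following property. Suppose that $(y,\tau)\in\mathcal T_\eps(B_1)$, $y\in C^\alpha(B_1)$, $\bar y=\fint_{B_1}y\ne0$, and
$$\int_{B_1}\big(e+|\tau|^2\big)\le\eta|\bar y|^2 .$$
Then $y\ne0$ in $B_{1/2}$ and \eqref{H2est} holds. The constants do not depend on the H\"older norm of $y$.
\end{Lemma}

\begin{proof}
Normalize $|\bar y|=1$ and let $\Lambda=\|\tau\|_{L^2}$.

\emph{Step 1: the frequency stays small.} Fix $x\in\overline B_{3/4}$. For $r\le r_0=\frac18$, set
\begin{equation}\label{HI}
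H(r)=\fint_{\partial B_r(x)}|y|^2,\qquad I(r)=\frac1{4\pi r}\int_{B_r(x)}e .
\end{equation}
These functions are locally absolutely continuous. Test the identities \eqref{id} with radial functions and radial vector fields, respectively. The trace of $\nabla y\odot\nabla y-\frac12eI$ is $-\frac12e-2w$ and $w\ge0$, so for a.e. $r$,
\begin{equation}\label{HI'}
rH'=2I+\frac1{2\pi r}\int_{B_r(x)}y\cdot\tau,\qquad rI'\ge2r^2\fint_{\partial B_r(x)}|\partial_ry|^2-C\Lambda(rI)^{1/2}.
\end{equation}
Where $H>0$, put
$$\mathcal N=I/H,\qquad \varpi=r\Lambda^2/H,\qquad q=rH'/(2H).$$
The trace and Poincar\'e inequalities give $H(r_0)\ge\frac12$ and $(\mathcal N+\varpi)(r_0)\le C\eta$. Let $(r_1,r_0]$ be the largest interval on which $H>0$ and $\mathcal N+\varpi\le\eta^{1/4}$.

Poincar\'e's inequality gives $\fint_{B_r(x)}|y|^2\le C(H+I)$. Hence, on $(r_1,r_0]$, \eqref{HI'} yields $|q-\mathcal N|\le C\varpi^{1/2}$. For small $\eta$ it follows that $2|q|\le C\eta^{1/8}\le\alpha\le\frac12$. Therefore
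\begin{equation}\label{lower}
H(r)\ge H(r_0)(r/r_0)^\alpha,\qquad \varpi(r)\le\varpi(r_0)(r/r_0)^{1/2}.
\end{equation}
By the Cauchy--Schwarz inequality, $q^2H\le r^2\fint_{\partial B_r(x)}|\partial_ry|^2$. Thus
$$r\mathcal N'\ge2q(q-\mathcal N)-C(\mathcal N\varpi)^{1/2}\ge-C\varpi^{1/2}.$$
Integration gives $\mathcal N+\varpi\le C\eta^{1/2}$ on $(r_1,r_0]$. By continuity $r_1=0$ if $\eta$ is small, and so
\begin{equation}\label{rel}
I(r)+r\Lambda^2\le C\eta^{1/2}H(r)\qquad\text{for }x\in\overline B_{3/4},\ 0<r\le r_0 .
\end{equation}
If $y(x)=0$, then $H(r)=O(r^{2\alpha})$, contrary to \eqref{lower}. Hence $y\ne0$ on $\overline B_{3/4}$.

\emph{Step 2: the oscillation is small.} Let $d(x)=\frac34-|x|$. By Step 1 and uniform continuity, there is a largest $\kappa\in(0,\frac1{20}]$ such that
$$|y-y(x)|\le\delta_0|y(x)|\quad\text{in }B_{\kappa d(x)}(x),\qquad\text{for all }x\in B_{3/4}.$$
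Apply Lemma \ref{H2} in these balls. With \eqref{rel} and the embedding $H^2\subset C^0$, we obtain
$$|y-y(x)|\le C\eta^{1/4}|y(x)|\quad\text{in }B_{\kappa d(x)/2}(x).$$
In $B_{2\kappa d(x)}(x)$ we have $d\ge\frac9{10}d(x)$, and every point of this ball is reached from $x$ in five steps of length at most $\frac25\kappa d(x)$. The last estimate applies at each step. Hence $|y-y(x)|\le C\eta^{1/4}|y(x)|\le\delta_0|y(x)|$ in $B_{2\kappa d(x)}(x)$ for small $\eta$. By maximality $\kappa=\frac1{20}$. Lemma \ref{H2} and a finite covering of $B_{1/2}$ now give \eqref{H2est}.
\end{proof}

\begin{Lemma}\label{compact}
There is $\alpha_0\in(0,\frac14)$ with the following property. Let $0<\eps_j\to0$ and $(y_j,\tau_j)\in\mathcal T_{\eps_j}(\T^3)$, with $|y_j|\le R$ and $\|\tau_j\|_{L^2}\le\Lambda$ for some $\Lambda>0$. Then, along a subsequence, $\int w_j\to0$ and $y_j$ converges uniformly and strongly in $H^1$ to a map $y\in C^{\alpha_0}(\T^3;\C)\cap H^2_\loc(\{y\ne0\})$.
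\end{Lemma}

\begin{proof}
Lemma \ref{flux} gives $\int e_j\le R\Lambda$. Fix $j$ and $x$, and define $H,I$ by \eqref{HI} for $y_j$. We have $H(r)\le2|\fint_{B_r(x)}y_j|^2+CI(r)$, and $H^2\subset C^{1/2}$. So we may fix $\alpha_0<\frac14$, depending only on $\eta(\frac12)$, such that
\begin{equation}\label{stop}
I(r)+r\Lambda^2\le\alpha_0H(r)
\end{equation}
implies the rescaled hypothesis of Lemma \ref{clear} in $B_r(x)$. From now on constants may depend on $R$ and $\Lambda$.

Let $r_x$ be the largest $r\in(0,\frac14]$ satisfying \eqref{stop}, and let $r_x=0$ if there is none. By \eqref{HI'}, $rH'\ge2I-Cr^{1/2}$. Hence $rH'\ge2\alpha_0H-Cr^{1/2}$ on $(r_x,\frac14)$, and so $H\le Cr^{2\alpha_0}$ there. For $r_x\le r\le\frac18$, $r>0$, it follows that
$$I(r)\le C\int_r^{2r}I(\rho)\frac{d\rho}\rho\le CH(2r)+Cr^{1/2}\le Cr^{2\alpha_0}.$$
The same bound is trivial for $\frac18\le r\le\frac14$. For $r\le r_x/2$, Lemma \ref{clear} and the embedding $H^1\subset L^6$ give
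$$r^{-1}\int_{B_r(x)}|\nabla y_j|^2\le C\frac r{r_x}\big(I(r_x)+r_x\Lambda^2\big)\le Cr^{2\alpha_0}.$$
By Morrey's lemma, $y_j$ is bounded in $C^{\alpha_0}$. Pass to a uniformly convergent subsequence. Its limit $y$ takes values in $\C$, since $\int W(y_j)\to0$.

By Lemma \ref{H2}, $y_j$ is bounded in $H^2$ on compact subsets of $\{y\ne0\}$. On such sets $\nabla y_j\to\nabla y$ in $L^2$, and $w_j\le C\eps_j^2|\Delta y_j-\tau_j|^2\to0$ in $L^1$. Finally, test the equation of $y_j$ with $y_j\min\{1,\delta/|y_j|\}$. The gradient term and the potential term are pointwise nonnegative, so
$$\int_{\{|y_j|\le\delta\}}e_j\le\delta\Lambda .$$
For large $j$ this set contains $\{|y|<\delta/2\}$. Letting $\delta\to0$ completes the proof.
\end{proof}

\section{Global existence of suitable weak solutions}

In this section we prove the existence statement of Theorem \ref{main}.

\subsection{The approximate system}
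Using the nearest point projection onto $M$ and a cut-off in $\hat y$, extend $\sA$ and $\sV$ to smooth functions of $(|y|,\hat y)\in[0,R]\times\mathbb S^{N-1}$ that satisfy \eqref{coerc}. For $\sA$, the radial and angular components are extended separately. The formula for $\sM$ already makes sense there. Let all three be independent of $|y|$ for $|y|\ge R$. Extend $\sQ$ to a function that is homogeneous of degree one, is smooth away from $0$, and has vanishing normal derivatives on $\C$. Extend $\psi$ affinely to $s\ge1$. Then $\Psi$ is bounded below and $\nabla\Psi$ is Lipschitz.

For small $\eps>0$, let $\chi_\eps(y)$ be $0$ for $|y|\le\eps^{1/2}$, be $1$ for $|y|\ge\eps^{1/4}$, and be affine in $\log|y|$ in between. Set
$$\sA_\eps=\chi_\eps\sA,\qquad \sV_\eps=\sV_*+\chi_\eps^2(\sV-\sV_*),\qquad \sM_\eps=\nu I+\min\{1,\eps^{-1/2}|y|\}(\sM-\nu I).$$
These coefficients are Lipschitz, are bounded uniformly in $\eps$, and satisfy \eqref{coerc}. Consider, with data $(u_0,y_0)$ and $\Dv u=0$, the system
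\begin{equation}\label{approx}
\begin{cases}
\dot y=\sA_\eps\nabla u+\sM_\eps h,& h=\Delta y-\eps^{-2}\nabla W(y)-\nabla\Psi(y),\\
\dot u+\nabla p+\eps\Delta^2u=\Dv\sT-h\cdot\nabla y,\quad&\sT=\sV_\eps\nabla u-\sA_\eps^*h .
\end{cases}
\end{equation}

We solve \eqref{approx} by the Fourier--Galerkin method, projecting both equations and the definition of $h$. Testing with $h$ and $u$ gives
\begin{equation}\label{bound}
\sup_t\int\big(|u|^2+e\big)+\int_0^\infty\!\!\int\big(|\nabla u|^2+|h|^2+\eps|\Delta u|^2\big)\le C .
\end{equation}
For fixed $\eps$, the approximations of $u$ are thus bounded in $L^2_tH^2_x\subset L^2_tL^\infty_x$ on bounded time intervals. The equations then bound $\partial_ty$ and $\Delta y$ in $L^2_tL^2_x$, and $\partial_tu$ in $L^2_tH^{-2}_x$. By the Aubin--Lions lemma, a subsequence converges strongly in $L^2_tH^1_x$ to a solution $(u_\eps,y_\eps)$ with the same regularity. Since $W(y_0)=0$, it satisfies \eqref{bound} with $C$ independent of $\eps$.

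The pressure, normalized to have mean zero, solves
\begin{equation}\label{pressure}
\Delta p=\Dv\Dv\sT-\Dv\big(u\cdot\nabla u+h\cdot\nabla y\big).
\end{equation}
The last bracket is bounded in $L^2_tL^1_x$, so $p_\eps$ is bounded in $L^2_tL^{4/3}_x$.

Next we check the maximum principle. Multiply the first equation by $y(|y|^2-R^2)_+/a(|y|)$. Let $G(0)=0$ and $G'(\rho)=\rho(\rho^2-R^2)_+/a(\rho)$. By \eqref{coerc}, \eqref{W} and (A4),
$$\frac d{dt}\int G(|y|)=\int(|y|^2-R^2)_+\,y\cdot h\le0 .$$
Hence $|y_\eps|\le R$.

The regularity above justifies multiplying the momentum equation by $u\phi$, and also the identity
$$\partial_t\big(\tfrac12e+\Psi(y)\big)=\Dv(\partial_ty\cdot\nabla y)-h\cdot\partial_ty .$$
By \eqref{bound}, $\eps\iint\Delta u\cdot\Delta(u\phi)\ge-C_\phi\eps^{1/2}$ for every test function $\phi\ge0$. Therefore
\begin{equation}\label{LEIeps}
\nu\iint\big(|\nabla u_\eps|^2+|h_\eps|^2\big)\phi\le\iint\big((\mathfrak e_\eps+w_\eps)\partial_t\phi-\mathfrak f_\eps\cdot\nabla\phi\big)+C_\phi\eps^{1/2}.
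\end{equation}

\subsection{Passage to the limit}
We work on bounded time intervals and take a diagonal subsequence. The derivatives $\partial_ty_\eps$ and $\partial_tu_\eps$ are bounded in $L^2_tL^{3/2}_x$ and $L^2_tH^{-2}_x$, respectively. By the Aubin--Lions lemma and interpolation,
$$y_\eps\to y\ \text{ in }C_tL^2_x,\qquad u_\eps\to u\ \text{ in }L^2_tL^4_x\cap L^3_tL^3_x .$$
Also $\nabla u_\eps,\dot y_\eps,h_\eps,\sT_\eps,p_\eps$ converge weakly to $\nabla u,\dot y,h,\sT,p$. The bounds on the time derivatives show that the initial data are attained.

\emph{Strong convergence of the gradients.} Let $\tau_\eps=h_\eps+\nabla\Psi(y_\eps)$ and
$$g_\eps(t)=\int\big(|\nabla y_\eps-\nabla y|^2+w_\eps\big)(\cdot,t).$$
These functions are uniformly bounded. For fixed $\Lambda$, Lemma \ref{compact} shows that $g_\eps(t)\mathbf 1_{\{\|\tau_\eps(t)\|_2\le\Lambda\}}\to0$ for a.e. $t$. The remaining times have measure at most $C\Lambda^{-2}$. Hence $\int g_\eps\,dt\to0$.

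\emph{The equations.} On $\{y\ne0\}$ the coefficients converge a.e. along a subsequence. So the first equation of \eqref{S} and the formula for $\sT$ hold there. Since $\dot y$ and $\sA\nabla u$ are tangent to $\C$, so is $h$. On $Z=\{y=0\}$ we have $\dot y=0$ and $\nabla y=0$ a.e., and we redefine $h=0$ there. This does not change $h\cdot\nabla y$ or $h\cdot y$, and it does not increase $|h|$.

It remains to identify $\sT$ on $Z$. Since $\sM_\eps=\sM$ where $\chi_\eps>0$, \eqref{vertex} gives
$$\sT_\eps-\sV_*\nabla u_\eps=\chi_\eps\,d\sQ(y_\eps)\dot y_\eps+O\big(|y_\eps|+\chi_\eps\dist(\hat y_\eps,M)\big)\big(|\nabla u_\eps|+|h_\eps|\big).$$
Here $\chi_\eps\dist(\hat y_\eps,M)\le C\eps^{-1/2}W(y_\eps)^{1/2}\to0$ in $L^2$. So the error term tends to $0$ in $L^1(Z)$. The main term differs by $O(|\log\eps|^{-1})|\dot y_\eps|$ from the material derivative of $(\chi_\eps\sQ)(y_\eps)$. That derivative is bounded in $L^2$. It converges weakly to the material derivative of $\sQ(y)$, which vanishes a.e. on $Z$. Thus $\sT=\sV_*\nabla u$ on $Z$, and \eqref{S} follows.

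\emph{The time slices.} By Fatou's lemma and Lemma \ref{compact}, $y(\cdot,t)\in C^{\alpha_0}\cap H^2_\loc(\{y\ne0\})$ for a.e. $t$. The identities \eqref{id} pass to the limit in space-time, with $\tau=h+\nabla\Psi(y)$. So does
$$\iint\nabla y_\eps:\nabla\big(\phi X(y_\eps)\big)=-\iint\phi\,\tau_\eps\cdot X(y_\eps)$$
for every $X\in C_c^\infty(\R^N\setminus\{0\};\R^N)$ with $X\cdot\nabla W\equiv0$. Countably many such fields span $T_y\C$ at every $y\in\C\setminus\{0\}$: take the tangential projection of a constant vector at the nearest point of $\C$, times a cut-off. Since $\tau$ is tangent, we obtain part (b) of Definition \ref{def:suitable}.

\emph{The local energy inequality.} Write
$$\partial_ty_\eps\cdot\nabla y_\eps=\dot y_\eps\cdot\nabla y_\eps-(\nabla y_\eps\odot\nabla y_\eps)u_\eps .$$
Only the last term needs attention in \eqref{LEIeps}. By Lemma \ref{flux},
$$\iint|\nabla y_\eps|^2(|u_\eps|-L)_+\le C\Big(\iint_{\{|u_\eps|>L\}}|\nabla y_\eps|^2+|u_\eps|^2\Big)^{1/2}.$$
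By the strong convergences, the right side tends to $0$ as $L\to\infty$, uniformly along the sequence. Hence $|\nabla y_\eps|^2|u_\eps|$ is equi-integrable, and the term converges by Vitali's theorem. This proves \eqref{LEI}, so the limit is a suitable weak solution. If the data do not depend on $x_3$, neither does this solution. \qed

\section{A linear system of Stokes type}

Both the blow-up limit and the higher regularity lead to systems of the form
\begin{equation}\label{lin}
\begin{cases}
\partial_tv=\sM\Delta v+\sA\nabla u+f,\\
\partial_tu+\nabla p=\Dv\big(\sV\nabla u-\sA^*\Delta v+g\big),\qquad\Dv u=0,
\end{cases}
\end{equation}
with $\sM\ge\nu I$ and $\sV\xi:\xi\ge\nu|\xi|^2$. Let $G_j=\partial_jv$. Then
$$\partial_tG_j=\nu\Delta G_j+\partial_j\big((\sM-\nu I)\Dv G+\sA\nabla u+f\big).$$
Writing $\Delta v=\Dv G$ in the second equation, we see that $U=(u,G)$ solves
\begin{equation}\label{stokes}
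\partial_tU+(\nabla p,0)=\Dv(\mathbb A\nabla U+F),\qquad \Dv u=0,
\end{equation}
where $F$ is formed from $f$ and $g$. The two terms containing $\sA$ cancel in the quadratic form of $\mathbb A$, so $\mathbb A\xi:\xi\ge\nu|\xi|^2$.

In the next lemma $Q=B\times(t_1,t_2)$, and local spaces refer to the cylinders $B'\times(t_1',t_2)$ with $B'\Subset B$ and $t_1'>t_1$.

\begin{Lemma}\label{linear}
Let $U\in L^2_tH^1_x$ solve \eqref{stokes} in $Q$, where $\mathbb A$ is continuous on $\overline Q$ and $\mathbb A\xi:\xi\ge\nu|\xi|^2$.
\begin{enumerate}
\item[(i)] If $2\le q_0\le q\le\frac53q_0$, $\nabla U\in L^{q_0}_\loc$ and $U,F\in L^q_\loc$, then $\nabla U\in L^q_\loc$.
\item[(ii)] Let $m\ge1$. If the spatial derivatives of $U,F,\mathbb A$ of order at most $m$ lie in $L^q_\loc$ for all $q<\infty$, then so does $\nabla^{m+1}U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathbb P$ be the Leray projection on the first three components and the identity on the others. On $\T^3$ and a bounded time interval, consider
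\begin{equation}\label{global}
\partial_tZ=\mathbb P\Dv(\tilde{\mathbb A}\nabla Z+F_1)+\mathbb PF_0,\qquad Z=\mathbb PZ,
\end{equation}
with zero initial data. If $\tilde{\mathbb A}$ is bounded and coercive, the energy estimate gives uniqueness in $L^2_tH^1_x$.

Suppose first that $F_0=0$ and $\tilde{\mathbb A}=\mathbb A_0$ is constant. On the range of $\mathbb P(\xi)$, the symbol $i\varsigma+\mathbb P(\xi)\mathbb A_0(\xi,\xi)$ has an inverse of norm at most $C(|\varsigma|+|\xi|^2)^{-1}$. The multiplier $\mathfrak m$ of the map $F_1\mapsto\nabla Z$ therefore satisfies
$$|\xi|^{|\beta|}|\varsigma|^j\,|\partial_\xi^\beta\partial_\varsigma^j\mathfrak m|\le C_{\beta,j}.$$
The Marcinkiewicz multiplier theorem and transference \cite{G} give
\begin{equation}\label{Lq}
\|\nabla Z\|_{L^q}\le C_q\|F_1\|_{L^q},\qquad 2\le q<\infty .
\end{equation}
By a Neumann series and uniqueness, \eqref{Lq} persists if $\|\tilde{\mathbb A}-\mathbb A_0\|_\infty$ is small in terms of $q$. If in addition $F_0\in L^{q_0}$, subtract the solution $Z_0$ of $\partial_tZ_0-\Delta Z_0=\mathbb PF_0$ with zero data. Since $\frac1q\ge\frac1{q_0}-\frac15$, we have $\nabla Z_0\in L^q$, and again $\nabla Z\in L^q$.

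We now localize without using the pressure. Take a small subcylinder in which $\mathbb A$ is close enough to a constant $\mathbb A_0$, and regard its base as a subset of $\T^3$. Let $\zeta$ and $\tilde\zeta$ be cut-off functions vanishing near its parabolic boundary, with $\tilde\zeta=1$ on the support of $\zeta$. Put
$$\tilde{\mathbb A}=\mathbb A_0+\tilde\zeta(\mathbb A-\mathbb A_0),\qquad Z=\big(\curl(-\Delta)^{-1}(\zeta\curl u),\ \zeta G\big).$$
Up to a function of time, the first component of $Z$ equals
$$\zeta u+\nabla(-\Delta)^{-1}(u\cdot\nabla\zeta)-\curl(-\Delta)^{-1}(\nabla\zeta\times u).$$
So $\nabla Z-\zeta\nabla U$ is obtained from $U$ by spatial operators of order zero, acting on the support of $\zeta$. Take the curl of the equation for $u$ and commute with $\zeta$. We find that $Z$ solves \eqref{global} with
$$F_1=\zeta F+\tilde{\mathbb A}(\zeta\nabla U-\nabla Z),$$
and with $F_0$ obtained from $U$ and $\mathbb A\nabla U+F$ by such operators of order zero. This proves (i).

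In case (ii), we have $F_1\in L^q_tW^{m,q}_x$ and $F_0,\nabla Z\in L^q_tW^{m-1,q}_x$ for all $q$. Apply $m-1$ spatial derivatives and one difference quotient to \eqref{global}. The difference quotient of $\nabla^{m-1}F_0$ is a derivative of an average of its translates. All resulting source terms are thus divergences of fields bounded in $L^q$, and \eqref{Lq} gives $\nabla^{m+1}Z\in L^q$.
\end{proof}

We record one consequence. Let $\mathbb A$ be constant, let $F=0$, and let $U\in L^\infty_tL^2_x\cap L^2_tH^1_x$ solve \eqref{stokes} in $Q_{1/2}$. Then $U\in L^{10/3}$, so $\nabla U\in L^{10/3}_\loc$. The Gagliardo--Nirenberg inequality gives $U\in L^{50/9}_\loc$. Since $\frac{50}9>5$,
\begin{equation}\label{lindecay}
\lim_{\rho\to0}\rho^{-3}\int_{Q_\rho}|U|^2=0 .
\end{equation}

\section{Partial regularity, Part I}

From now on we consider suitable weak solutions. Constants may depend on the coefficients, on $\C$, and on the exponent $\alpha$ in Definition \ref{def:suitable}. For $z=(x,t)$ and $0<r\le\frac14$ with $r^2<t$, let $J_r=(t-r^2,t)$ and define
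\begin{align*}
K(z,r)&=\operatorname*{ess\,sup}_{J_r}\ r^{-1}\int_{B_r(x)}\big(|u|^2+|\nabla y|^2\big),&
\DD(z,r)&=r^{-1}\int_{Q_r(z)}\big(|\nabla u|^2+|h|^2\big),\\
P(z,r)&=r^{-5/2}\int_{J_r}\inf_{c\in\R}\|p-c\|^2_{L^{4/3}(B_r(x))},&
\Phi(z,r)&=r^{-3}\int_{Q_r(z)}\big(|u|^2+|\nabla y|^2\big).
\end{align*}
Put $E=K+\DD+P+r^2$. We omit $z$ when it is fixed, and a star denotes the same quantity on $Q_r^*(z)$. Note that $E(\rho)\le(r/\rho)^{5/2}E(r)$ for $\rho\le r$.

\begin{Lemma}\label{step}
There are $\theta\in(0,\frac14)$, $\eps_*>0$ and $C_0\ge1$ such that $\DD(r)+r\le\eps_*$ implies
\begin{equation}\label{stepest}
E(\theta r)\le\tfrac14E(r)+C_0\Phi(r).
\end{equation}
The same holds for the starred quantities.
\end{Lemma}

\begin{proof}
Both cases have the same proof. Quantities without an argument are taken at radius $r$, and we assume $\DD\le1$. Test \eqref{LEI} with a standard cut-off function for $Q_{r/2}$ in $Q_{3r/4}$, and treat $\partial_t\Psi(y)$ as a source. Since $\Dv u=0$, we may subtract functions of time $c_1,c_2$ from $|u|^2$ and $p$. This gives
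\begin{align*}
(K+\DD)(r/2)\le{}&C\Phi+\frac C{r^2}\int_{Q_r}(|\nabla u|+|h|)(|u|+|\nabla y|)+\frac C{r^2}\int_{Q_{3r/4}}|\nabla y|^2|u|\\
&+\frac C{r^2}\int_{Q_r}\big(\big||u|^2-c_1\big|+|p-c_2|\big)|u|+\frac Cr\int_{Q_r}|\partial_ty| .
\end{align*}
The first integral term is at most $C(\Phi\DD)^{1/2}$. For the second, apply Lemma \ref{flux} with $f$ equal to $|u|$ times a spatial cut-off. It is at most $C\big((\Phi\DD)^{1/2}+\Phi+r^2\Phi^{1/2}\big)$. For the third, take $c_1,c_2$ to be the means over $B_r$, and use
$$\big\||u|^2-c_1\big\|_{3/2}\le C\|u\|_2\|\nabla u\|_2,\qquad \|u\|_4\le C\|u\|_2^{1/4}\|\nabla u\|_2^{3/4}+Cr^{-3/4}\|u\|_2 .$$
It is at most $C\DD^{1/2}E+CP^{1/2}(\Phi^{1/8}\DD^{3/8}+\Phi^{1/2})$. The fourth is at most $Cr^2(\DD^{1/2}+\Phi)$. By Young's inequality, for each $\kappa>0$,
\begin{equation}\label{cacc}
(K+\DD)(r/2)\le C(\kappa+\DD^{1/2}+r)E+C_\kappa\Phi .
\end{equation}

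The pressure satisfies \eqref{pressure}. Let $p_1$ be the Newtonian potential of the right side of \eqref{pressure}, after $\sT$ and $u\cdot\nabla u+h\cdot\nabla y$ have been multiplied by $\mathbf 1_{B_{r/2}}$. With all norms taken on $B_{r/2}$,
$$\|p_1\|_{4/3}\le Cr^{3/4}\|\sT\|_2+Cr^{1/4}\|u\cdot\nabla u+h\cdot\nabla y\|_1 .$$
The function $p-p_1$ is harmonic in $B_{r/2}$. Hence
$$P(\theta r)\le C\theta^4P+C\theta^{-5/2}\big(\DD(r/2)+K\DD\big).$$
Together with \eqref{cacc}, this gives
$$E(\theta r)\le C\theta^2E+C\theta^{-5/2}\big((\kappa+\DD^{1/2}+r)E+C_\kappa\Phi\big).$$
Choose first $\theta$, and then $\kappa$ and $\eps_*$.
\end{proof}

To treat both parts of Theorem \ref{main} together, we define for $\bar y\in\R^N$
$$\langle\bar y\rangle=|\bar y|\quad\text{if }\beta_1(0)\ne0,\qquad\qquad\langle\bar y\rangle=1\quad\text{if }\beta_1(0)=0 .$$
In the following decay lemma, the scale at which $E$ is halved may depend on the solution and on the cylinder.

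\begin{Lemma}\label{decay}
There are $\eps_0>0$ and $j_0\in\mathbb N$ such that, if $E(z,r)\le\eps_0\langle y_{z,r}\rangle^2$, then
$$E(z,\theta^jr)\le\tfrac12E(z,r)\qquad\text{for some }1\le j\le j_0 .$$
\end{Lemma}

\begin{proof}
Suppose not. Then there are solutions and cylinders $Q_{r_i}(z_i)$, with means $\bar y_i=y_{z_i,r_i}$, such that
$$\delta_i^2:=E(z_i,r_i)\le\frac{\langle\bar y_i\rangle^2}i,\qquad E(z_i,\theta^jr_i)>\tfrac12\delta_i^2\quad\text{for }1\le j\le i .$$
In particular $r_i\le\delta_i\to0$. Set
$$E_j=\limsup_{i\to\infty}\delta_i^{-2}E(z_i,\theta^jr_i),\qquad \Phi_j=\limsup_{i\to\infty}\delta_i^{-2}\Phi(z_i,\theta^jr_i).$$
These numbers are finite, $E_j\ge\frac12$, and Lemma \ref{step} gives $E_{j+1}\le\frac14E_j+C_0\Phi_j$. With $\kappa=1/(4C_0)$, we will show that
\begin{equation}\label{goal}
\Phi_j\le\kappa E_j+o(1)\qquad\text{as }j\to\infty .
\end{equation}
This implies $E_j\to0$, which is a contradiction.

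Define on $Q_1$
$$(u_i,y_i,h_i,p_i)(x,t)=\Big(\frac{r_iu}{\delta_i},\ y,\ \frac{r_i^2h}{\delta_i},\ \frac{r_i^2p}{\delta_i}\Big)(x_i+r_ix,\ t_i+r_i^2t),\qquad v_i=\frac{y_i-\bar y_i}{\delta_i},$$
and subtract from $p_i$ its mean over $B_1$. Then
\begin{equation}\label{scaled}
\begin{cases}
\partial_tv_i=\sA(y_i)\nabla u_i+\sM(y_i)h_i-\delta_iu_i\cdot\nabla v_i,\\
\partial_tu_i+\nabla p_i=\Dv\big(\sV(y_i)\nabla u_i-\sA(y_i)^*h_i\big)-\delta_i\big(u_i\cdot\nabla u_i+h_i\cdot\nabla v_i\big).
\end{cases}
\end{equation}
The map $y_i$ has tension $\delta_i\tau_i$, where $\tau_i=h_i+O(r_i^2/\delta_i)=h_i+O(r_i)$.

The normalization bounds $u_i$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$, $\nabla v_i$ in $L^\infty_tL^2_x$, $h_i$ in $L^2$, and $p_i$ in $L^2_tL^{4/3}_x$. By \eqref{scaled}, $\partial_tv_i$ is bounded in $L^2_tL^{3/2}_x$ and $\partial_tu_i$ in $L^2_tH^{-2}_x$. Since $v_i$ has mean zero, it is bounded in $L^\infty_tH^1_x$. Along a subsequence,
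$$(u_i,v_i)\to(u_\infty,v)\ \text{ in }L^2(Q_1),\qquad h_i\rightharpoonup h_\infty,\qquad p_i\rightharpoonup p_\infty .$$
We may assume that one of the following two cases occurs.

\smallskip
\emph{Case 1: $|\bar y_i|/\delta_i\to\infty$.} Along a subsequence, $(|y_i|,\hat y_i)$ converges in measure to a constant in $[0,R]\times M$. So $\sA,\sM,\sV$ and $\Pi$, evaluated at $y_i$, converge boundedly in measure to constants. Let $\Pi_0$ be the limit of $\Pi(y_i)$. Then $\nabla v=\Pi_0\nabla v$.

Let $S_i$ be the set of times at which $\|\tau_i(t)\|^2_{L^2(B_1)}\le|\bar y_i|/\delta_i$. The measure of its complement tends to $0$. Also $|\fint_{B_1}y_i(t)|\ge|\bar y_i|-C\delta_i$. For large $i$, Lemma \ref{clear} therefore applies to $y_i(t)$ for a.e. $t\in S_i$. It gives $y_i(t)\ne0$ in $B_{1/2}$ and
$$\|v_i(t)\|_{H^2(B_{1/2})}\le C\big(1+\|\tau_i(t)\|_{L^2(B_1)}\big).$$
Thus $\mathbf 1_{S_i}v_i$ is bounded in $L^2_tH^2_x(Q_{1/2})$, and it converges to $v$ in $L^2$. Hence $v\in L^2_tH^2_x(Q_{1/2})$, and $\mathbf 1_{S_i}\nabla v_i\to\nabla v$ in $L^2(Q_{1/2})$ by interpolation. The remaining times are negligible by the $L^\infty_tL^2_x$ bound. So $\nabla v_i\to\nabla v$ in $L^2(Q_{1/2})$.

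Passing to the weak limit in $\mathbf 1_{S_i}\tau_i=\mathbf 1_{S_i}\Pi(y_i)\Delta v_i$ gives $h_\infty=\Pi_0\Delta v=\Delta v$. Therefore $(u_\infty,v)$ solves \eqref{lin} with constant coefficients and $f=g=0$. By \eqref{lindecay}, $\Phi_j\to0$.

\smallskip
\emph{Case 2: $|\bar y_i|/\delta_i$ is bounded.} This is possible only if $\beta_1(0)=0$. Along a subsequence, $Y_i=y_i/\delta_i$ converges in $L^2(Q_1)$ to some $Y$, and $y_i\to0$. Hence $\sA(y_i)\to0$ and $\sV(y_i)\to\sV_*$ boundedly in measure. Thus $u_\infty$ solves a Stokes system with constant coefficients, and \eqref{lindecay} applies to $U=u_\infty$.

Let $\mu$ be a weak limit of the measures $|\nabla Y_i|^2dx\,dt$ in $Q_1$. By \eqref{scaled} and Definition \ref{def:tension},
\begin{align*}
\tfrac12\partial_t|Y_i|^2&=a(|y_i|)\,Y_i\cdot h_i+Y_i\cdot\sA(y_i)\nabla u_i-y_i\cdot(u_i\cdot\nabla Y_i),\\
\tfrac12\Delta|Y_i|^2&=|\nabla Y_i|^2+Y_i\cdot\tau_i .
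\end{align*}
Both $|Y_i||\sA(y_i)|$ and $|y_i||u_i|$ tend to $0$ in $L^2$. With $a_0=a(0)$, we conclude that
$$(\partial_t-a_0\Delta)|Y|^2=-2a_0\mu\qquad\text{in }Q_1 .$$
Let $\Gamma=|t|^{-3/2}\exp\big(-|x|^2/(4a_0|t|)\big)$ be the backward heat kernel. Let $\phi$ be a cut-off function equal to $1$ on $Q_{1/2}$ and vanishing near the parabolic boundary of $Q_1$. Let $\chi(t)\in[0,1]$ be smooth, nonincreasing, and zero near $t=0$. Then
$$2a_0\int\Gamma\phi\chi\,d\mu=\int|Y|^2(\partial_t+a_0\Delta)(\Gamma\phi\chi)\le C\int_{Q_1}|Y|^2,$$
with $C$ independent of $\chi$. Hence $\int_{Q_{1/2}}\Gamma\,d\mu<\infty$.

On $A_\rho=\overline B_\rho\times[-\rho^2,-\kappa\rho^2]$ we have $\Gamma\ge c_\kappa\rho^{-3}$. By dominated convergence, $\rho^{-3}\mu(A_\rho)\to0$ as $\rho\to0$. The rest of $Q_\rho$ has duration $\kappa\rho^2$, and there we use the bound provided by $K$. For $\rho=\theta^j$ we obtain
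$$\Phi_j\le\rho^{-3}\int_{Q_\rho}|u_\infty|^2+\rho^{-3}\mu(A_\rho)+\kappa E_j .$$
This proves \eqref{goal} in Case 2 as well.
\end{proof}

Iterating the lemma gives the $\eps$-regularity theorem.

\begin{Proposition}\label{epsreg}
There are $\eps_1>0$ and $\gamma\in(0,1)$ such that, if $E^*(z_0,r)\le\eps_1\langle y^*_{z_0,r}\rangle^2$, then
\begin{equation}\label{morrey}
E(z,\rho)\le C(\rho/r)^{2\gamma}\qquad\text{for }z\in Q^*_{r/2}(z_0),\ 0<\rho\le r/2 .
\end{equation}
Moreover, $y$ is H\"older continuous near $z_0$. If $\beta_1(0)\ne0$, then $y(z_0)\ne0$.
\end{Proposition}

\begin{proof}
Write $E^*=E^*(z_0,r)$ and $\bar y=y^*_{z_0,r}$. By Poincar\'e's inequality and \eqref{S}, whenever $E(z,\rho)\le1$,
\begin{equation}\label{osc}
\fint_{Q_\rho(z)}|y-y_{z,\rho}|\le C\int_{Q_\rho(z)}\big(\rho^{-4}|\nabla y|+\rho^{-3}|\partial_ty|\big)\le CE(z,\rho)^{1/2}.
\end{equation}
The same holds on starred cylinders. Fix $z\in Q^*_{r/2}(z_0)$ and let $\rho_0=r/2$. Then $E(z,\rho_0)\le6E^*$ and $|y_{z,\rho_0}-\bar y|\le C(E^*)^{1/2}$.

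We construct radii $\rho_l$ with $\theta^{j_0}\le\rho_{l+1}/\rho_l\le\theta$ and $E(z,\rho_l)\le6\cdot2^{-l}E^*$. Suppose that $\rho_0,\dots,\rho_l$ have been found. Summing \eqref{osc} gives $|y_{z,\rho_l}-\bar y|\le C(E^*)^{1/2}$, with $C$ independent of $l$. For small $\eps_1$ this implies $\langle y_{z,\rho_l}\rangle\ge\frac12\langle\bar y\rangle$, and Lemma \ref{decay} provides $\rho_{l+1}$.

This proves \eqref{morrey}, with $\theta^{2\gamma j_0}=\frac12$. H\"older continuity follows from \eqref{osc} and Campanato's theorem. If $\beta_1(0)\ne0$, letting $l\to\infty$ gives $|y(z_0)|\ge\frac12|\bar y|>0$.
\end{proof}

\begin{Proposition}\label{smooth}
Suppose that $E(z,\rho)\le C\rho^{2\gamma}$ for all $z$ near $z_0$ and all small $\rho$, and that $y(z_0)\ne0$. Then $(u,y)$ is smooth near $z_0$.
\end{Proposition}

\begin{proof}
By \eqref{osc}, $y$ is continuous near $z_0$. We work in a small cylinder around $z_0$ in which $|y-y(z_0)|\le\delta_0|y(z_0)|$. Lemma \ref{H2}, applied on time slices, gives $\nabla^2y\in L^2_\loc$. We have $h=\Delta y-\Xi$, where
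$$\Xi=\mathrm{II}_y(\nabla y,\nabla y)+\nabla\Psi(y)$$
and $\mathrm{II}$ is the second fundamental form of $\C$. After a change of pressure, $(u,y)$ solves \eqref{lin} with
$$f=-u\cdot\nabla y-\sM\Xi,\qquad g=-u\otimes u-\nabla y\odot\nabla y+\sA^*\Xi .$$
Thus $U=(u,\nabla y)$ solves \eqref{stokes}. Here $\mathbb A$ is a smooth function of $y$, and $F$ is a polynomial of degree two in $U$ whose coefficients are smooth functions of $y$.

We use Hedberg's argument \cite{H}. Let $\mathcal M$ be the spatial maximal function of $|\nabla U|$ restricted to a smaller cylinder. Poincar\'e's inequality on dyadic balls and the bound on $K$ give, locally, a.e., and for all small $\rho$,
$$|U|\le C\rho\,\mathcal M+C\rho^{\gamma-1}.$$
Optimizing in $\rho$, we get
$$|U|^2+|F|\le C(1+\mathcal M)^\vartheta,\qquad\vartheta=\frac{2-2\gamma}{2-\gamma}<1 .$$
So $\nabla U\in L^{q_0}_\loc$ implies $U,F\in L^{q_0/\vartheta}_\loc$. Lemma \ref{linear}(i) then gives $\nabla U\in L^q_\loc$ for $q=q_0\min\{1/\vartheta,5/3\}$. Starting from $q_0=2$, we reach every finite exponent.

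By Lemma \ref{linear}(ii) and induction, all spatial derivatives of $U$ lie in $L^q_\loc$ for all $q<\infty$. Equation \eqref{pressure} now gives $p\in L^2_tH^m_x$ locally, for every $m$. By \eqref{S}, the same is true of $\partial_tu$ and $\partial_ty$. Hence all spatial derivatives of $u$ and $y$ are continuous.
\end{proof}

\section{Partial regularity, Part II}

It remains to verify the hypothesis of Proposition \ref{epsreg} from the dissipation alone. The dissipation contains $h$ but not $\nabla^2y$, so the smallness of $\nabla y$ needs a separate argument.

\begin{Lemma}\label{second}
Suppose that $\DD^*(z_0,r)\to0$ as $r\to0$, and let
$$\ell=\limsup_{r\to0}\fint_{Q^*_r(z_0)}|y|^2 .$$
Then there are radii $\rho_i\to0$ such that $E^*(z_0,\rho_i)\to0$ and $|y^*_{z_0,\rho_i}|^2\to\ell$.
\end{Lemma}

\begin{proof}
Split $\Phi^*=\Phi_u^*+\Phi_y^*$ into the contributions of $u$ and $\nabla y$.

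\emph{Step 1: $E^*$ is bounded.} Apply Lemma \ref{flux} with $f=\zeta^2$, where $\zeta$ is a cut-off function for $B_r$ in $B_{2r}$. After Young's inequality and integration in time,
$$\Phi_y^*(r)\le C\big(1+\DD^*(2r)^{1/2}\big).$$
Poincar\'e's inequality gives, for $l\in\mathbb N$,
\begin{equation}\label{uu}
\Phi_u^*(\theta^lr)\le C\theta^{2l}K^*(r)+C\theta^{-3l}\DD^*(r).
\end{equation}
Fix $l$ with $CC_0\theta^{2l}\le\frac14$. For large $j$, Lemma \ref{step} yields
$$E^*(\theta^{j+1})\le\tfrac14E^*(\theta^j)+\tfrac14E^*(\theta^{j-l})+C .$$
Hence $E^*(r)$ is bounded as $r\to0$. Letting $r\to0$ and then $l\to\infty$ in \eqref{uu}, we obtain $\Phi_u^*(r)\to0$.

\emph{Step 2: a blow-up.} Choose $r_i\to0$ with $\fint_{Q^*_{r_i}(z_0)}|y|^2\to\ell$, and let $y_i(x,t)=y(x_0+r_ix,t_0+r_i^2t)$ on $Q_2^*$. By Step 1, $y_i$ is bounded in $L^\infty_tH^1_x$, and
$$\|\partial_ty_i\|_{L^1(Q_2^*)}\le C\big((\DD^*)^{1/2}+(\Phi_u^*\Phi_y^*)^{1/2}\big)(2r_i)\to0 .$$
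Since $|y_i|\le R$, a subsequence converges in $L^2(Q_2^*)$ to a map $Y=Y(x)$. The tensions of $y_i$ tend to $0$ in $L^2(Q_2^*)$. So $|Y|^2$ is subharmonic, and
$$|\nabla y_i|^2\rightharpoonup\tfrac12\Delta|Y|^2\qquad\text{as measures in }Q_2^* .$$
By the definition of $\ell$,
$$\fint_{B_2}|Y|^2\le\ell=\fint_{B_1}|Y|^2 .$$
The spherical means of $|Y|^2$ are nondecreasing, so they are constant on $(0,2)$. Hence $\Delta|Y|^2=0$ in $B_2$. Consequently $\nabla y_i\to0$ in $L^2(Q_1^*)$, and $Y$ is a constant with $|Y|^2=\ell$.

For each fixed $j\ge0$ we now have $\Phi^*(\theta^jr_i)\to0$ and $y^*_{z_0,\theta^jr_i}\to Y$. Lemma \ref{step} and Step 1 give $\limsup_iE^*(\theta^jr_i)\le C4^{-j}$. A diagonal choice completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Existence was proved in \S3. Given a suitable weak solution, let
$$\Sigma_0=\Big\{z:\ \limsup_{r\to0}\DD^*(z,r)>0\Big\}.$$
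We apply the covering argument of \cite{CKN}. Fix $\delta,T>0$ and let $S$ be the part of $\Sigma_0\cap\{t<T\}$ on which the upper limit exceeds $\delta$. By the Lebesgue differentiation theorem, $S$ has Lebesgue measure zero. By Vitali's covering lemma,
$$\mathcal P^1(S)\le\frac C\delta\int_V\big(|\nabla u|^2+|h|^2\big)$$
for every open set $V\supset S$. Hence $\mathcal P^1(S)=0$, and so $\mathcal P^1(\Sigma_0)=0$.

Suppose that $\beta_1(0)=0$. Let $\Sigma$ be the complement of the open set of points near which $E(z,\rho)\le C\rho^{2\gamma}$ holds, for some $C$ and all small $\rho$. By Lemma \ref{second} and Proposition \ref{epsreg}, $\Sigma\subset\Sigma_0$. Outside $\Sigma$ the Morrey bound holds by definition, $y$ is locally H\"older continuous by \eqref{osc}, and Proposition \ref{smooth} applies wherever $y\ne0$. This proves (ii), and also (i) in this case.

Suppose that $\beta_1(0)\ne0$. Let $\Sigma=\Sigma_0$, and let $\mathcal O$ be the largest open set in which $(u,y)$ is smooth and $y\ne0$. If $z_0\notin\Sigma_0$ and $\ell>0$, then Lemma \ref{second} provides a radius at which Proposition \ref{epsreg} applies. By Proposition \ref{smooth}, $z_0\in\mathcal O$. So $\ell=0$ at every point outside $\mathcal O\cup\Sigma$, which is (i).

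Finally, if the solution does not depend on $x_3$, then $\DD^*(z,r)$ is at most twice the integral of $|\nabla u|^2+|h|^2$ over a planar parabolic cylinder of radius $r$. This tends to $0$ at every point, so $\Sigma_0$ is empty.
\end{proof}

\end{document}
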